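\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{constr}[thm]{Construction}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bH}{\mathbb H}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lv}{\mathcal L}
\newcommand{\dbar}{\bar\partial}

\title[Weak positivity for families of surface pairs]{Weak positivity of
logarithmic forms on the base of a family of surfaces or surface pairs}
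\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the base of a maximally varying smooth family of surfaces of
any non-negative Kodaira dimension has weakly positive logarithmic cotangent
bundle. The same holds for log smooth families of klt surface pairs of log
general type. Neither minimality nor a Torelli property is assumed.
\end{abstract}

\maketitle

\section{Introduction}

The base of a maximally varying family of smooth curves of genus at least two
has big logarithmic cotangent bundle. Products of curves show that this fails
as soon as the fibres are surfaces. In 2002 Viehweg and Zuo asked whether a
semi-positivity statement survives.

\begin{problem}[Viehweg--Zuo, {\cite[Problem~1.5(a)]{VZ02}}]\label{problem}
Let $Y$ be a projective manifold and $S$ a reduced normal crossing divisor.
Suppose that $U=Y\setminus S$ carries a family of canonically polarized
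manifolds whose Kodaira--Spencer map is injective and locally split. Is
$\Omega^1_Y(\log S)$ weakly positive?
\end{problem}

\begin{defn}[Weak Positivity]
A vector bundle $E$ on $Y$ is \emph{weakly positive} if there are an ample
line bundle $H$ and a dense Zariski open set $U^\circ$ such that, for every
$\alpha>0$, the bundle $\Sym^{\alpha\beta}E\otimes H^\beta$ is generated over
$U^\circ$ by its global sections for some $\beta>0$.
\end{defn}

The companion question, whether $K_Y+S$ is big, was answered by Campana and
P\u aun \cite{CP15}. Their theorem was extended to fibres with good minimal
models by Popa and Schnell \cite{PS17}, and to log smooth pairs of log general
type by Wei and Wu \cite{WW23}. Problem~\ref{problem} makes sense in the same
generality. It concerns all quotients of $\Omega^1_Y(\log S)$ on a general
curve, and not only the determinant.

Zuo \cite{Zuo00} gave a positive answer when the fibres satisfy the local
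Torelli theorem. This leaves out, for example, Dolgachev surfaces. They are
elliptic and have moduli, but they have no holomorphic $2$-forms and no
nontrivial \'etale covers. The Finsler metrics of
\cite{Sch12,TY15,BPW22,Den22} need no Torelli theorem, but the estimates
proved for them concern the holomorphic sectional curvature, which does not
give weak positivity.

We answer the question for two-dimensional fibres, in every non-negative
Kodaira dimension and also for pairs.

\begin{thm}[Weak Positivity for Surfaces and Surface Pairs]\label{main}
Let $Y$ be a complex projective manifold, $S$ a reduced simple normal crossing
(snc) divisor, and $f:(X,D)\to U=Y\setminus S$ a log smooth family of
projective surfaces. Assume that one of the following holds.
\begin{enumerate}
\item $D=0$, the fibres have non-negative Kodaira dimension, and
$\Var(f)=\dim U$.
\item There is a $\bQ$-divisor $\Delta$ supported on $D$, with coefficients
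in $[0,1)$, such that $K_X+\Delta$ is big on the general fibre and the log
canonical models of the fibres of $(X,\Delta)$ have maximal variation.
\end{enumerate}
Then $\Omega^1_Y(\log S)$ is weakly positive.
\end{thm}

Taking $\Delta=(1-\varepsilon)D$ gives the following statement about open
surfaces.

\begin{cor}[Log Canonically Polarized Pairs]
If $K_X+D$ is $f$-ample and the Kodaira--Spencer map
$T_U\to R^1f_*T_{X/U}(-\log D)$ is generically injective, then
$\Omega^1_Y(\log S)$ is weakly positive.
\end{cor}

We do not treat fibres of dimension three or more. Nor do we treat the
stronger question, also raised in \cite{VZ02}, whether one can take
$U^\circ=U$.

To describe the proof, suppose that $D=0$ and that the fibres carry
bicanonical forms. The square root $s$ of such a form $\sigma$ is a
holomorphic $2$-form on a double cover. For a tangent vector $v$ of $U$ put
\[
N(v)=\sup_\sigma\frac{\|\theta_vs\|}{\|s\|},
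\]
where $\theta$ is the Higgs field of the family of covers. For curves this
formula gives the Teichm\"uller norm; see \cite{DWZZ20} for a proof of its
plurisubharmonicity by $L^2$ extension. The first step (Section~\ref{finsler})
shows that $N$ is bounded on logarithmic vector fields, although the covers
degenerate, and that it is generically a norm. The second step
(Section~\ref{last}) shows that $\log N$ is plurisubharmonic. For a single
$\sigma$ the curvature has a term of the wrong sign, coming from
$\theta_v:H^{1,1}\to H^{0,2}$. At a maximizing $\sigma$, however, the second
variation in $\sigma$ bounds the whole map $\theta_v:H^{2,0}\to H^{1,1}$ by
$N(v)$. Since the Hodge structure of a double cover is real, these two maps
have the same norm, and the bad term is absorbed exactly.

The use of cyclic covers along pluricanonical divisors is due to Viehweg and
Zuo \cite{VZ02}. The idea of proving generic injectivity of the first Higgs
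map by a maximum principle is Deng's \cite{Den22}. Taking a maximum along
compact fibres to remove negative directions of a Levi form is familiar from
the theory of $q$-plurisubharmonic functions; compare \cite{Slo86}.

\section{Preliminaries}

Throughout, $f$ is as in Theorem~\ref{main} and $\dim U>0$. In case (1) we put
$\Delta=0$. \emph{Log smooth} means that $f$ is smooth and projective with
connected fibres, and that $D$ is a reduced snc divisor whose strata are
smooth over $U$. We write $(X_b,D_b)$ for the fibre over $b$, and
$\Lv_\xi\varphi=\partial\dbar\varphi(\xi,\bar\xi)$ for the Levi form of a
function $\varphi$.

\begin{notation}[Relative Measures]
Let $z_1,z_2$ be fibre coordinates, $z_D$ a local equation of $D$, and
$dV=dz_1\wedge dz_2\wedge d\bar z_1\wedge d\bar z_2$. The \emph{weight} of a
relative measure $a\,dV$ is $\log(a|z_D|^2)$. It is a local weight of a
singular metric on $K_{X/U}+D$. For a meromorphic form
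$\sigma=\phi\,(dz_1\wedge dz_2)^m$ we put $|\sigma|^{2/m}=|\phi|^{2/m}dV$.
\end{notation}

\begin{notation}[The Integer $m$]\label{m}
If $H^0(2K_{X_b}+D_b)\ne0$ for general $b$, set $m=2$. Otherwise fix any $m>2$
for which $H^0(mK_{X_b}+(m-1)D_b)\neq0$ for general $b$. Such an $m$ exists
because $\kappa(K_{X_b}+\Delta_b)\ge0$.

Choose a dense affine open set $U^\circ\subset U$ on which
$h^0(2K_{X_b}+D_b)$ is constant and the spaces $H^0(mK_{X_b}+(m-1)D_b)$ form a
trivial vector bundle $U^\circ\times W$. Thus $W$ consists of the rational
$m$-canonical forms on $X_b$ that are regular outside $D_b$ and satisfy
\[
M(b,\sigma):=\int_{X_b}|\sigma|^{2/m}<\infty .
\]
By dominated convergence, $M$ is continuous on $U^\circ\times W$.
\end{notation}

\begin{constr}[Roots of Pluricanonical Forms]\label{roots}
Extract an $m$-th root $s$ of the universal form $\sigma$ over
$U^\circ\times W$. The resulting cover is equivariant for the $\bC^*$-action
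$(\sigma,s)\mapsto(\lambda^m\sigma,\lambda s)$. Take an equivariant log
resolution. By generic smoothness there is an open set
\[
P=\{\delta\ne0\}\subset U^\circ\times W,
\]
with $\delta$ regular and homogeneous of degree $l\geq1$ in $\sigma$, over
which we obtain a log smooth family of possibly disconnected projective
surfaces $(Z,E)$. Each comes with a map $g:Z\to X_b$ of degree $m$ such that
$E=g^{-1}(D_b)_{\rm red}$ and $s^m=g^*\sigma$. The $2$-form $s$ is square
integrable, hence holomorphic on $Z$. We shrink $U^\circ$ so that every fibre
$P_b$ is non-empty.

Let $\mathbb T$ be the transcendental part of the variation $H^2(Z,\bQ)$. At a
very general point of $P$ it is the orthogonal complement of the
N\'eron--Severi group. It is polarized by the intersection form, which we
divide by $m$. Let
\[
\bH=H^{2,0}\oplus H^{1,1}\oplus H^{0,2}
\]
be the eigenspace of $\mathbb T\otimes\bC$, for the group of $m$-th roots of
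unity, that contains $s$. Then $\|s\|^2=M$ in the Hodge metric.
\end{constr}

Write the Gauss--Manin connection as $\nabla=D'+D''+\theta+\theta^*$, where
$D'+D''$ is the Chern connection of the Hodge bundles. The operators
$\theta_\xi$ commute with each other. For a holomorphic section $e$ of a Hodge
bundle, Griffiths' curvature formula \cite{Gri70} gives, where $e\neq0$,
\begin{equation}\label{griffiths}
\Lv_\xi\log\|e\|^2=
\frac{\|(D'_\xi e)^\perp\|^2+\|\theta^*_{\bar\xi}e\|^2-\|\theta_\xi e\|^2}
{\|e\|^2}.
\end{equation}
Here $\perp$ denotes the component orthogonal to $e$.

\begin{lem}[Properties of $\bH$]\label{hodge}
At every point $(b,\sigma)\in P$ the following hold.
\begin{enumerate}
\item The map $\tau\mapsto\nabla_\tau s$ is an isomorphism from the vertical
tangent space $W$ onto $H^{2,0}$. In particular $\theta_\tau s=0$.
\item For every tangent vector $\xi$, the operator norms satisfy
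\[
\|\theta_\xi:H^{1,1}\to H^{0,2}\|\le\|\theta_\xi:H^{2,0}\to H^{1,1}\|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The elements of $H^{2,0}$ are the forms $(\tau/\sigma)s$, where $\tau$ is
a rational $m$-canonical form on $X_b$ with
\begin{equation}\label{L2}
\int_{X_b}|\tau/\sigma|^2\,|\sigma|^{2/m}<\infty .
\end{equation}
Such a $\tau$ is locally square integrable outside $D_b$, hence regular there.
H\"older's inequality gives $\int|\tau|^{2/m}<\infty$. So $\tau\in W$.

Conversely, let $\sigma$ be general, and pass to a log resolution of $D_b$ and
of the linear system $W$. By Bertini's theorem the moving part $\{w=0\}$ of
$\sigma$ is smooth and transversal to the remaining divisors $\{x_i=0\}$. For
every $\tau\in W$ the integrand in \eqref{L2} is then
$O(|w|^{2/m-2}\prod|x_i|^{2a_i})$ with $a_i>-1$, so it is integrable. As
$H^{2,0}$ has constant rank, $\tau\mapsto(\tau/\sigma)s$ is an isomorphism
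$W\to H^{2,0}$ at all points of $P$.

Over the complement of $D_b$ and the zeros of $\sigma$ the cover is \'etale.
Differentiating $\sigma^{1/m}$ shows that $\nabla_\tau s$ and
$\frac1m(\tau/\sigma)s$ have the same periods on compact cycles in this open
part of $Z$. Their difference is therefore a combination of classes of curves.
It lies in $\bH$, so it vanishes at very general points of $P$, and hence
everywhere.

(2) If $m=2$, then $\bH$ is defined over $\bQ$. The intersection form
identifies $H^{0,2}$ isometrically with the dual of $H^{2,0}$, and $H^{1,1}$
with its own dual. Since it is flat, the two maps are transposes of each other
up to sign.

If $m>2$, an element of $H^{0,2}$ is the conjugate of a holomorphic $2$-form
$\alpha$ in the inverse eigenspace. The product $\alpha s$ descends to a
rational bicanonical form $\tau$ on $X_b$, for which $\int|\tau|$ and
$\int|\tau|^2/|\sigma|^{2/m}$ are finite. So $\tau$ is regular outside $D_b$
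and has at most simple poles along $D_b$. By Notation~\ref{m} it is zero. Thus
$H^{0,2}=0$.
\end{proof}

\section{The positivity of relative canonical divisors}

We use three known results. The first is the only place where maximal
variation enters.

\begin{thm}[Kawamata, Viehweg, Kov\'acs--Patakfalvi]\label{big}
Let $f':X'\to Y'$ be a flat morphism of projective manifolds with connected
fibres, and $\Delta'$ a $\bQ$-divisor with snc support and coefficients in
$[0,1)$. Assume one of the following.
\begin{enumerate}
\item $\Delta'=0$, the general fibre has a good minimal model, and
$\Var(f')=\dim Y'$.
\item The general fibre of $(X',\Delta')$ is of log general type, and the log
canonical models of the fibres have maximal variation.
\end{enumerate}
Then for every divisor $A$ on $Y'$ there is an $r>0$ with
$H^0(r(K_{X'/Y'}+\Delta')-f'^*A)\neq0$.
\end{thm}

Indeed, in case (1) some $f'_*\omega^k_{X'/Y'}$ is big, by
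\cite[Thm.~1.1]{Kaw85} and \cite[Thm.~3.5]{Vie83}. This gives a section outside
the preimage of a subset of codimension two, and the section extends because
$f'$ is flat. In case (2) the divisor $K_{X'/Y'}+\Delta'$ is big
\cite[Sect.~9]{KP17}.

\begin{thm}[Berndtsson--P\u aun \cite{BP08,BP10}; see also
{\cite[Sect.~4]{PT18}}]\label{NS}
The relative measure on $f^{-1}(U^\circ)$ defined pointwise by
\[
\nu_0|_{X_b}=\sup\{|\sigma|^{2/m}:\ \sigma\in W,\ M(b,\sigma)\le1\}
\]
has plurisubharmonic weight.
\end{thm}

This measure satisfies
\begin{equation}\label{mass}
\int_{X_b}\nu_0\le\dim W .
\end{equation}
To see this, choose a basis $(\sigma_i)$ in the compact set $\{M\le1\}$ with
determinant of largest modulus. By Cramer's rule every element of that set has
coordinates of modulus at most $1$. Since $2/m\le1$, we get
$\nu_0\le\sum|\sigma_i|^{2/m}$.

\begin{thm}[Optimal $L^2$ Extension \cite{Blo13,GZ15}; see
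{\cite[Thm.~14.4]{HPS18}}]\label{OT}
Let $\mathcal X\to\bD$ be a smooth projective family over the unit disc, and
$L$ a line bundle with a metric of plurisubharmonic weight $\varphi$. Every
square integrable section $\tau_0$ of $K_{\mathcal X_0}+L$ extends to a section
$(\tau_t)$ of $K_{\mathcal X/\bD}+L$ such that, with $d\lambda$ the Lebesgue
measure,
\[
\frac1\pi\int_{\bD}\Bigl(\int_{\mathcal X_t}|\tau_t|^2e^{-\varphi}\Bigr)
d\lambda(t)\le\int_{\mathcal X_0}|\tau_0|^2e^{-\varphi}.
\]
\end{thm}

We need Theorem~\ref{big} in the following analytic form.

\begin{cor}\label{measure}
There is a dominant generically finite morphism $U'\to U$, with $U'$ smooth,
such that over every dense Zariski open set $U''\subset U'$ the pulled-back
family carries a relative measure $\nu$ with the following properties.
\begin{enumerate}
\item Locally on $U''$ we have $\nu=e^\psi|\rho|^{2/r}$, where $\psi$ is smooth
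and $\rho\not\equiv0$ is a section of $r(K_{X/U}+\Delta)$.
\item The curvature of its weight is at least $f^*\omega$, for a K\"ahler form
$\omega$ on $U''$.
\item The function $b\mapsto\int_{X_b}\nu$ is bounded and tends to $0$ at
infinity in $U''$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply semistable reduction \cite{ALT18} to a compactification of $(X,D)$. We
obtain an alteration $Y'\to Y$ and a modification $X'$ of the pulled-back
family, both smooth and projective. In suitable local coordinates,
$f':X'\to Y'$ expresses the coordinates $t_i$ of $Y'$ as products of disjoint
sets of coordinates of $X'$, and the preimage of $D$ lies in a union of
coordinate hyperplanes. The divisors $\{t_i=0\}$ for which the product has more
than one factor lie in an snc divisor $S'\subset Y'$. Let $U'$ be the preimage
of $U$.

On the generic fibre write $K_{X'}+\Delta'=\pi^*(K_X+\Delta)+F$, where $\pi$ is
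the modification and $\Delta',F\ge0$ have no common component. Denote the
closure of $\Delta'$ by the same letter. It has coefficients less than $1$ and
lies over $D$, and the log canonical model of the general fibre is unchanged.
Since surfaces of non-negative Kodaira dimension have good minimal models,
Theorem~\ref{big} applies in both cases of Theorem~\ref{main}.

Take $A=A_0+\Gamma$, where $A_0$ is ample and $\Gamma$ is an effective divisor
containing $S'\cup(Y'\setminus U'')$. Multiply the resulting section by the
equation $s_\Gamma$ of $\Gamma$. This gives a section $\rho$ of
$r(K_{X'/Y'}+\Delta')-f'^*A_0$. Put $\nu=|\rho|^{2/r}$, using a positively
curved metric on $A_0$, and push it down by $\pi$. Then (1) and (2) hold.

In a chart as above, $K_{X'/Y'}$ is generated by a product of two forms of the
type $dx_j/x_j$ or $dx_j$. The components of $\Delta'$ occur among the
coordinates of the second type, and have coefficients less than $1$. So the
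mass of $\nu$ on a fibre in this chart is at most
\[
C\,|s_\Gamma|^{2/r}\prod_{\{t_i=0\}\subset S'}\bigl(1+\bigl|\log|t_i|\bigr|\bigr)^2 .
\]
This tends to zero along $\Gamma$, which proves (3).
\end{proof}

\section{A Finsler metric on the parametrizing space}\label{finsler}

Let $v\in T_bU^\circ$ and $\sigma\in P_b$. By Lemma~\ref{hodge}(1), the vector
$\theta_\xi s$ is the same for all lifts $\xi$ of $v$ to $P$. We denote it by
$\theta_vs$.

\begin{defn}[The Seminorm $N$]
For $v\in T_bU^\circ$ put
\[
N(v)=\sup_{\sigma\in P_b}\frac{\|\theta_vs\|}{\|s\|}.
\]
The quotient is unchanged by scaling $\sigma$. The function $N$ is lower
semicontinuous on $TU^\circ$.
\end{defn}

For a Beltrami form $\mu=\sum\mu^i_j\,d\bar z_j\otimes\partial/\partial z_i$
put $\tr(\mu\bar\mu)=\sum\mu^i_j\overline{\mu^j_i}$. This is the trace of the
square of the antilinear endomorphism defined by $\mu$. It depends neither on
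a frame nor on a metric.

\begin{lem}\label{beltrami}
Let $V$ be a $C^\infty$ section of $T_X(-\log D)|_{X_b}$ lifting $v$, and let
$\mu=\dbar V$. Then for all $\sigma\in P_b$,
\[
\|\theta_vs\|^2\le\int_{X_b}\tr(\mu\bar\mu)\,|\sigma|^{2/m}.
\]
\end{lem}

\begin{proof}
Let $\kappa\in H^1(Z,T_Z(-\log E))$ be the Kodaira--Spencer class of a lift of
$v$. By functoriality $dg(\kappa)=g^*[\mu]$ in
$H^1(Z,g^*T_{X_b}(-\log D_b))$.

As a section of $m(K_{X_b}+D_b)$, the form $\sigma$ vanishes along $D_b$.
Hence $s$ is a section of $g^*(K_{X_b}+D_b)$ vanishing along $E$. Contraction
with $s$ followed by pull-back of forms gives a map
\[
g^*T_{X_b}(-\log D_b)\longrightarrow\Omega^1_Z(\log E)(-E)\subset\Omega^1_Z ,
\]
whose composite with $dg$ is contraction with $s$ on $Z$. So
$\theta_vs=\kappa\lrcorner\,s$ is represented by the $\dbar$-closed
$(1,1)$-form $\gamma=g^*\mu\lrcorner\,s$, which is smooth on all of $Z$. A
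computation in the coordinates $z_1,z_2$ gives
$-\gamma\wedge\bar\gamma=\tr(\mu\bar\mu)\,s\wedge\bar s$.

Write $\gamma=\gamma_0+\dbar\alpha$ with $\gamma_0$ harmonic. By Stokes'
theorem, and in particular from $\int d\alpha\wedge d\bar\alpha=0$, we get
\[
-\int_Z\gamma\wedge\bar\gamma
=-\int_Z\gamma_0\wedge\bar\gamma_0
+\int_Z\partial\alpha\wedge\overline{\partial\alpha}
\ \ge\ m\,\|\theta_vs\|^2 .
\]
The lemma follows, as $g$ has degree $m$.
\end{proof}

\begin{prop}[Boundedness]\label{bounded}
There is an open set $Y_1\supset U$ of $Y$, whose complement has codimension at
least two, such that $N$ is bounded near every point of the total space of
$T_Y(-\log S)|_{Y_1}$.
\end{prop}

\begin{proof}
Extend $f$ to a morphism $\bar X\to Y$ of projective manifolds such that
$\Sigma=\bar D+f^{-1}(S)_{\rm red}$ is snc. After removing a subset of $S$ of
codimension at least two in $Y$, the divisor $S$ is smooth and every stratum
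of $\Sigma$ lying over $S$ is smooth over $S$. Over the remaining set $Y_1$ we
have an exact sequence of vector bundles
\[
0\to\mathcal T\to T_{\bar X}(-\log\Sigma)\to f^*T_Y(-\log S)\to0 .
\]
Choose a $C^\infty$ splitting. Its $\dbar$ is a smooth $(0,1)$-form with values
in the bundle of maps $f^*T_Y(-\log S)\to\mathcal T$. Evaluating it on the
conjugates of vectors of $\mathcal T$ gives antilinear endomorphisms $\mu_v$ of
$\mathcal T$. They are linear in $v$ and smooth on $f^{-1}(Y_1)$. As $f$ is
proper, $\tr(\mu_v\bar\mu_v)\le C|v|^2$ locally over $Y_1$, where $|\cdot|$ is a
smooth metric on $T_Y(-\log S)$. Lemma~\ref{beltrami} gives $N(v)^2\le C|v|^2$.
\end{proof}

\begin{prop}[Non-degeneracy]\label{nondeg}
After shrinking $U^\circ$, we have $N(v)>0$ for every nonzero $v\in TU^\circ$.
\end{prop}

\begin{proof}
The Higgs field is algebraic. So, after shrinking $U^\circ$, the spaces
\[
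\cN_b=\{v\in T_bU:\ \theta_vs=0\text{ for all }\sigma\in P_b\}
\]
form a subbundle $\cN\subset TU^\circ$. Suppose that $\cN\ne0$. In
Corollary~\ref{measure} choose $U''$ \'etale over $U^\circ$, and pull
everything back to $U''$.

\smallskip
\noindent\textbf{Step 1: Discs tangent to $\cN$.}
Let $b:\bD\to U''$ be a holomorphic disc tangent to $\cN$. Consider
$\log M(b(t),\sigma)$ on $\bD\times W$. Where $\delta\ne0$ it equals
$\log\|s\|^2$, and $\theta s$ vanishes in all tangent directions. So it is
plurisubharmonic there by \eqref{griffiths}. As $M$ is continuous, it is
plurisubharmonic on all of $\bD\times W$. Thus $M(b(t),\tau_t)^m$ is
subharmonic for every holomorphic map $t\mapsto\tau_t\in W$.

\smallskip
\noindent\textbf{Step 2: Comparison with an $L^2$ norm.}
For $0<\varepsilon<1$ put $\nu_\varepsilon=\nu_0^{1-\varepsilon}\nu^\varepsilon$.
For $\tau\in W\setminus0$ define
\[
|\tau|^2_b=\int_{X_b}\frac{|\tau|^2}{\nu_\varepsilon^{\,m-1}}\in(0,\infty],
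\qquad R(b,\tau)=\frac{M(b,\tau)^m}{|\tau|_b^2}.
\]
H\"older's inequality and \eqref{mass} give
\begin{equation}\label{holder}
R(b,\tau)\le\Bigl(\int_{X_b}\nu_\varepsilon\Bigr)^{m-1}
\le C\Bigl(\int_{X_b}\nu\Bigr)^{\varepsilon(m-1)}.
\end{equation}
If $M(b,\tau)=1$, then $|\tau|^2\le\nu_0^m$, so
$|\tau|_b^2\le\int\nu_0(\nu_0/\nu)^{\varepsilon(m-1)}$. The density of $\nu_0$
lies in $L^p$ for some $p>1$. On a fixed fibre with $\rho\not\equiv0$, the last
integral is therefore finite for small $\varepsilon$. Fix such an
$\varepsilon$. Then $R_0=\sup R$ is positive. By \eqref{holder} and
Corollary~\ref{measure}(3), $R_0$ is finite, and the points with $R\ge R_0/2$
lie over a compact set $Q\subset U''$.

\smallskip
\noindent\textbf{Step 3: Extension.}
Regard $\tau$ as a section of $K_{X_b}+L$, where $L=(m-1)(K_{X/U}+D)$. Then
$|\tau|_b$ is its $L^2$ norm for the weight $\varphi$ equal to $m-1$ times that
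of $\nu_\varepsilon$. By Theorem~\ref{NS} and Corollary~\ref{measure}(2), the
curvature of $\varphi$ is at least $\varepsilon(m-1)f^*\omega$.

Integrate nowhere vanishing local sections of $\cN$. By compactness of $Q$, we
find a constant $c>0$ such that every point of $Q$ is the centre of a disc
$b:\bD\to U''$ tangent to $\cN$, over which $\varphi-c|t|^2$ is
plurisubharmonic.

Suppose that $R(b(0),\tau_0)\ge R_0/2$. Extend $\tau_0$ by Theorem~\ref{OT},
using the weight $\varphi-c|t|^2$. Put
$c_1=\frac1\pi\int_\bD e^{c|t|^2}d\lambda>1$. By Step~1,
\begin{align*}
c_1M(b(0),\tau_0)^m
&\le\frac1\pi\int_\bD M(b(t),\tau_t)^me^{c|t|^2}d\lambda\\
&\le\frac{R_0}\pi\int_\bD|\tau_t|^2_{b(t)}\,e^{c|t|^2}d\lambda
\ \le\ R_0\,|\tau_0|^2_{b(0)} .
\end{align*}
Hence $R\le\max(R_0/2,R_0/c_1)<R_0$ everywhere, a contradiction.
\end{proof}

\begin{thm}[Reduction to a Maximum Principle]\label{reduction}
Theorem~\ref{main} follows from the next assertion.
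\begin{itemize}
\item[$(*)$] Let $v$ be a holomorphic map from a neighbourhood of
$\overline\bD$ to $TU^\circ$, and let $h_0$ be harmonic near $\overline\bD$.
If $\log N(v(t))^2\le h_0(t)$ on $\partial\bD$, then the same inequality holds
on $\bD$.
\end{itemize}
\end{thm}

\begin{proof}
Let $u=\log N^2$, and let $u^*$ be its upper semicontinuous regularization on
$TU^\circ$. By $(*)$, the value of $u$ at the centre of a small linear disc is
at most the mean of $u^*$ on its boundary. By Fatou's lemma the same is true
of $u^*$, so $u^*$ is plurisubharmonic. By Proposition~\ref{bounded} it extends
to a plurisubharmonic function on the total space of $T_Y(-\log S)$ over $Y_1$.
It then extends over $Y$, since the remaining set has codimension at least two.

Put $\Omega=\Omega^1_Y(\log S)$ and $d=\dim Y$. Let $p:\bP\to Y$ be the bundle
of lines in $T_Y(-\log S)$, so that $p_*\cO(k)=\Sym^k\Omega$. By homogeneity,
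$u^*$ defines a singular metric $\mathsf h$ on $\cO(1)$ with semi-positive
curvature. This metric is locally bounded over $U^\circ$, by
Proposition~\ref{nondeg} and the lower semicontinuity of $N$.

Choose $H_0$ such that $\cO(1)\otimes p^*H_0$ is ample, and let $A$ be very
ample on $Y$. Put $H=\omega_Y\otimes\det\Omega\otimes H_0\otimes A^d$. We have
$\omega_\bP=\cO(-d)\otimes p^*(\omega_Y\otimes\det\Omega)$. So Nadel's
vanishing theorem shows that, for every $k\geq1$, the sheaf
\[
p_*\bigl(\cO(k)\otimes\mathcal I(\mathsf h^{k+d-1})\bigr)\otimes H
\ \subset\ \Sym^k\Omega\otimes H
\]
is $0$-regular with respect to $A$, hence globally generated. The inclusion is
an equality over $U^\circ$. Since $H$ does not depend on $k$, the bundle
$\Omega$ is weakly positive.
\end{proof}

\section{The maximum principle}\label{last}

It remains to prove $(*)$. We first identify the derivative of $\theta_vs$
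with respect to $\sigma$. By Lemma~\ref{hodge}(1), each $v\in T_bU^\circ$ has a
unique lift $\tilde v\in T_{(b,\sigma)}P$ with $D'_{\tilde v}s=0$.

\begin{lem}\label{symmetry}
Fix $v\in T_bU^\circ$, and regard $e=\theta_vs$ as a section of $H^{1,1}$ over
$P_b$. At any point of $P_b$, and for any $\tau\in W$,
\[
\theta_\tau e=0,\qquad D'_\tau e=\theta_{\tilde v}(\nabla_\tau s).
\]
\end{lem}

\begin{proof}
We have $\theta_\tau e=\theta_{\tilde v}\theta_\tau s=0$. For the second
identity, extend $\tilde v$ and $\tau$ to constant vector fields in a product
chart of $U^\circ\times W$. Flatness gives
$\nabla_\tau\nabla_{\tilde v}s=\nabla_{\tilde v}\nabla_\tau s$. Along $P_b$ we
have $\nabla_{\tilde v}s=D'_{\tilde v}s+e$, and the first summand vanishes at
the given point. So the $(1,1)$-component of the left side is $D'_\tau e$. As
$\nabla_\tau s$ is a section of $H^{2,0}$, the $(1,1)$-component of the right
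side is $\theta_{\tilde v}(\nabla_\tau s)$.
\end{proof}

\begin{thm}\label{final}
Assertion $(*)$ holds.
\end{thm}

\begin{proof}
Let $b(t)$ be the base point of $v(t)$. By Proposition~\ref{bounded} there is a
constant $C>0$ with $N(v(t))^2\le C$ and $N(b'(t))^2\le C$ on $\overline\bD$. On
\[
\mathcal P=\{(t,\sigma)\in\overline\bD\times W:\ \delta(b(t),\sigma)\ne0\}
\]
consider the holomorphic section $e=\theta_{v(t)}s$ of $H^{1,1}$ and the
functions
\[
G=\log\|e\|^2-\log\|s\|^2,\qquad \beta=\log|\delta|^2-ml\log\|s\|^2 .
\]
Both are invariant under scaling of $\sigma$. Since $M$ is continuous and
positive for $\sigma\ne0$, the function $\beta$ is bounded above, and it tends
to $-\infty$ along $\{\delta=0\}\subset\overline\bD\times\bP(W)$. After scaling
$\delta$ we may assume that $\beta\le0$.

Suppose that $(*)$ fails. Then $G>h_0$ at some point of $\mathcal P$. For small
$c>0$, the function $h=h_0+c(1-|t|^2)$ still satisfies $G>h$ at that point,
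while $G\le h$ over $\partial\bD$. Choose $\eta>0$ with $\eta C<c$, and put
$k=1+1/\eta$.

\smallskip
\noindent\textbf{Step 1: An approximate maximum.}
Put
\[
\Psi=\exp\bigl(k(G-h)\bigr)+\varepsilon\beta ,
\]
where $\varepsilon>0$ is so small that $\sup\Psi>1$ and $\varepsilon ml\le\eta$.
The first term is continuous and bounded. So $\Psi$ attains its maximum at a
point $x\in\mathcal P$. As $\Psi\le1$ over $\partial\bD$, this point lies over
the open disc. Moreover $G(x)>h(x)$, so $e\neq0$ at $x$. Scale $\sigma$ so that
$\|s\|=1$ at $x$, and put $q=\|e\|^2$. For every tangent vector $\xi$ at $x$,
\begin{equation}\label{max}
0\ge\Lv_\xi\Psi
=\Lambda\bigl(\Lv_\xi(G-h)+k\,|\partial_\xi(G-h)|^2\bigr)
-\varepsilon ml\,\Lv_\xi\log\|s\|^2,
\end{equation}
where $\Lambda=k\exp(k(G-h))>1$.

\smallskip
\noindent\textbf{Step 2: The vertical directions.}
We claim that, at $x$,
\begin{equation}\label{norm}
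\|\theta_{\tilde v}:H^{2,0}\to H^{1,1}\|^2\le(1+\eta)\,q .
\end{equation}
Let $\alpha\in H^{2,0}$ be orthogonal to $s$. By Lemma~\ref{hodge}(1) we can
write $\alpha=\nabla_\tau s$ with $\tau\in W$. Formula \eqref{griffiths} and
Lemma~\ref{symmetry} give
\[
\Lv_\tau\log\|s\|^2=\|\alpha\|^2,\qquad
\partial_\tau G=\frac{\langle\theta_{\tilde v}\alpha,e\rangle}{q}=:y,
\]
\[
\Lv_\tau G\ge\frac{\|\theta_{\tilde v}\alpha\|^2}{q}-|y|^2-\|\alpha\|^2 .
\]
Substituting in \eqref{max}, and using $k-1=1/\eta$ and
$\varepsilon ml/\Lambda\le\eta$, we obtain
\[
\frac{\|\theta_{\tilde v}\alpha\|^2}{q}+\frac{|y|^2}{\eta}
\le(1+\eta)\|\alpha\|^2 .
\]
Since $\theta_{\tilde v}s=e$, it follows for all $z\in\bC$ that
\[
\frac{\|\theta_{\tilde v}(zs+\alpha)\|^2}{q}
\le|z|^2+2|z||y|+\frac{\|\theta_{\tilde v}\alpha\|^2}{q}
\le(1+\eta)\bigl(|z|^2+\|\alpha\|^2\bigr).
\]
This proves \eqref{norm}.

\smallskip
\noindent\textbf{Step 3: The horizontal direction.}
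Let $\xi$ be the lift of $\partial/\partial t$ at $x$ with $D'_\xi s=0$. Put
$a=\|\theta_\xi s\|^2$, so that $0\le a\le C$. By \eqref{griffiths} we have
$\Lv_\xi\log\|s\|^2=-a$. Since the Higgs operators commute,
Lemma~\ref{hodge}(2) and \eqref{norm} give
\[
\|\theta_\xi e\|^2=\|\theta_{\tilde v}\theta_\xi s\|^2\le(1+\eta)\,q\,a .
\]
Applying \eqref{griffiths} to $e$, we find
\[
\Lv_\xi G\ge-(1+\eta)a+a\ge-\eta C .
\]
As $\Lv_\xi h=-c$, inequality \eqref{max} yields
\[
0\ge\Lambda(c-\eta C)+\varepsilon ml\,a>0 ,
\]
a contradiction.
\end{proof}

Theorems~\ref{reduction} and~\ref{final} together prove Theorem~\ref{main}.

\end{document}
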